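\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

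\title{Superlinearity of the length of geodesics\\ in critical first passage percolation on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent
{\bf Abstract:} Let $d\ge 3$ and attach i.i.d.\ non-negative passage times to the edges of $\Z^d$.
The model is critical when a passage time vanishes with probability $p_c$, the threshold of bond percolation.
It has long been expected that geodesics then have superlinear length.
This was known in the plane and in high dimension. We prove it in every dimension.
The result comes from a statement on critical Bernoulli percolation: the probability that an open path of $N$ steps travels a distance proportional to $N$ is exponentially small in $N$.
It also follows that the time constant of the chemical distance tends to infinity when $p$ decreases to $p_c$.

\section{Introduction and main results}

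\subsection{Bernoulli percolation}

Fix $d\ge 3$. Under $\P_p$, the edges of the nearest-neighbour lattice $\Z^d$ are independently open with probability $p$ and closed otherwise.
The critical parameter is denoted by $p_c$. It belongs to $(0,1)$, and almost surely there is no infinite open cluster when $p<p_c$.
The Harris inequality and the BK inequality can be found in Chapter 2 of \cite{Grimmett}.

\subsection{Paths}

A path $\pi=(x_0,\dots,x_n)$ is a sequence of distinct vertices in which consecutive vertices are neighbours.
Its length is $\ell(\pi)=n$. It is open if all its edges are open.
Two vertices are connected inside a set if they are joined by an open path whose vertices all belong to this set.
We write $\|\cdot\|$ for the Euclidean norm and $B(x,r)$ for the closed Euclidean ball.

\subsection{First passage percolation}

\subsubsection{Model}

Let $(\tau_e)$ be i.i.d.\ random variables indexed by the edges, with law $F$ on $[0,+\infty)$.
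The time $\tau(\pi)$ of a path is the sum of the $\tau_e$ over its edges, and $T(x,y)$ is the infimum of $\tau(\pi)$ over the paths from $x$ to $y$.
A path achieving the infimum is a geodesic.
Let $\cN(x)$ be the smallest length of a geodesic from $0$ to $x$, with $\cN(x)=+\infty$ if there is none.

\subsubsection{Time constant}

With $\tau_1,\dots,\tau_{2d}$ independent of law $F$, consider the usual moment condition
\begin{equation}\label{e:moment}
\E\big[\min(\tau_1,\dots,\tau_{2d})^d\big]<\infty .
\end{equation}
The next statement combines Theorems 1.7 and 6.1 of \cite{Kesten} with the sharpness of the percolation transition \cite{AizenmanBarsky,Menshikov}.

\begin{theorem}[\cite{Kesten}]\label{t:shape}
Under \eqref{e:moment}, there is a seminorm $\mu_F$ on $\R^d$ such that, almost surely,
$T(0,x)=\mu_F(x)+o(\|x\|)$ as $\|x\|\to\infty$.
It vanishes identically if and only if $F(\{0\})\ge p_c$.
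\end{theorem}

\subsubsection{Length of geodesics}

Away from the critical point, $\cN(x)$ is of order $\|x\|$. This is due to Kesten \cite{Kesten} when $F(\{0\})<p_c$, and to Zhang and Zhang \cite{ZhangZhang,Zhang} when $F(\{0\})>p_c$.
Such bounds are a basic tool in the study of the time constant. For instance, Gou\'er\'e and Th\'eret \cite{GouereTheret} derive the continuity of the time constant in the Boolean model from a linear bound on the length of geodesics, and they point to the critical case as the one where this bound should fail.

The problem of the length of critical geodesics goes back to Kesten \cite[p.~259]{Kesten}. It has been solved in two situations.
\begin{itemize}
\item In the plane, Damron and Tang \cite{DamronTang} proved that $\cN(x)\ge\|x\|^s$ for some $s>1$ and all $x$ far enough.
They use the method of Aizenman and Burchard \cite{AizenmanBurchard}, which needs thin rectangles to be hard to cross.
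An earlier result on critical crossings is due to Kesten and Zhang \cite{KestenZhang}.
\item In high dimension, the correlation length is of order $(p_c-p)^{-1/2}$ \cite{Hara}, and superlinearity follows by comparing $p_c$ with a smaller parameter.
This relies on the lace expansion, whose convergence is known for $d\ge 11$ \cite{FitznerHofstad}.
See \cite{GuHutchcroftLi} for distances in the slightly supercritical regime.
\end{itemize}
Neither planar crossing estimates nor the lace expansion are available when $3\le d\le 10$.

\subsection{Main results}

\subsubsection{Goal}

Our aim is to remove the restriction on the dimension.

\begin{theorem}\label{t:critical}
Let $d\ge 3$. If \eqref{e:moment} holds and $F(\{0\})=p_c$, then almost surely
\[
\lim_{\|x\|\to\infty}\frac{\cN(x)}{\|x\|}=+\infty .
\]
\end{theorem}

The proof gives no rate. In particular, we do not obtain the power law of \cite{DamronTang}, which remains open for $3\le d\le 10$.

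\subsubsection{Sub-ballisticity and its consequences}

For $\alpha>0$, set
\[
\Pi_N(\alpha)=\P_{p_c}\big[\text{there is an open path }(x_0,\dots,x_N)\text{ with }x_0=0\text{ and }\|x_N\|\ge\alpha N\big].
\]
All our results are derived from the following one.

\begin{theorem}\label{t:main}
Let $d\ge 3$. For every $\alpha>0$,
\[
\limsup_{N\to\infty}\frac1N\log\Pi_N(\alpha)<0 .
\]
\end{theorem}

Above $p_c$ the analogous statement is false for small $\alpha$, by \cite{AntalPisztora}.
An exponential bound survives small perturbations, and this gives an estimate which is uniform near the critical point.

\begin{theorem}\label{t:uniform}
For every $A>0$ there is $\delta=\delta(d,A)>0$ with the following property.
Let $F$ and $b>0$ satisfy $F([0,b))\le p_c+\delta$.
Then almost surely, for all but finitely many $x$, every path $\pi$ from $0$ to $x$ with $\ell(\pi)\le A\|x\|$ satisfies $\tau(\pi)\ge\delta b\|x\|$.
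\end{theorem}

Thus the linear bounds recalled above blow up on both sides of the critical point.

\begin{corollary}\label{c:bernoulli}
For every $A>0$, if $p$ is close enough to $p_c$ and $F=p\delta_0+(1-p)\delta_1$, then $\liminf_{\|x\|\to\infty}\cN(x)/\|x\|\ge A$ almost surely.
\end{corollary}

When $p>p_c$, Garet and Marchand \cite{GaretMarchand} showed that there is a norm $\mu^{\rm ch}_p$ such that, if $0$ belongs to the infinite cluster, the length of the shortest open path from $0$ to $x$ is almost surely equivalent to $\mu_p^{\rm ch}(x)$ as $x$ tends to infinity in this cluster.
This norm is continuous in $p$ on $(p_c,1]$ \cite{GMPT}. We obtain its behaviour at the endpoint: the asymptotic shape shrinks to a point.

\begin{corollary}\label{c:chemical}
We have $\lim_{p\downarrow p_c}\ \inf_{\|x\|=1}\mu_p^{\rm ch}(x)=+\infty$.
\end{corollary}

\paragraph{Plan of the proof of Theorem \ref{t:main}.}
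We assume that the theorem fails, and we build an infinite cluster at some $p<p_c$. There are four steps.
\begin{itemize}
\item[$(i)$] Consider the largest speed whose cost is subexponential. Paths with this speed are straight at all large scales around most of their vertices.
\item[$(ii)$] We make such a path turn by reflecting the configuration above one of its vertices.
The difficulty is that the position of the corner may be impossible to recover afterwards.
We therefore resample a slab around the corner, as thick as can be done while keeping a connection.
The corner is then localized at the scale of this slab, and its exact height has been erased.
As a result, turning inside a prescribed thin window costs only a constant factor. This is the main step.
\item[$(iii)$] A path which turns repeatedly, at geometrically decreasing scales, can be steered towards almost any point.
With a bound on relative entropy, this shows that certain arm probabilities decay with an arbitrarily small exponent.
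\item[$(iv)$] With so small an exponent, a long path is very likely to emit a long arm in another direction. A block argument concludes.
\end{itemize}
Reflecting parts of a path and counting preimages is an idea of Hammersley and Welsh \cite{HammersleyWelsh}.
Duminil-Copin and Hammond \cite{DuminilHammond} used it to prove that self-avoiding walk is sub-ballistic, and their theorem is the model for Theorem \ref{t:main}.
To our knowledge, the resampling in $(ii)$ is new.
The entropy bound is a coarse-grained count of paths, of the kind used in \cite{Kesten}.
Step $(iv)$ is a finite-size criterion in the spirit of Bezuidenhout and Grimmett \cite{BezuidenhoutGrimmett}.

\subsection{Organization of the paper}

Section \ref{s:speed} contains the proof of Theorem \ref{t:main}. Step $(i)$ is Section \ref{s:regular}, step $(ii)$ is Section \ref{s:turn}, step $(iii)$ is Sections \ref{s:entropy} and \ref{s:arms}, and step $(iv)$ is Section \ref{s:blocks}.
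The other results are deduced in Section \ref{s:proofs}. Two classical lemmas are recalled in the Appendix.

\section{Control on the speed of critical paths}
\label{s:speed}

\subsection{Regular vertices, cone points}
\label{s:regular}

\paragraph{Framework and conventions.}
Throughout Section \ref{s:speed} we assume that Theorem \ref{t:main} is false. We write $\P=\P_{p_c}$, except in Section \ref{s:blocks}.

The \emph{height} $h(x)$ of $x\in\R^d$ is the sum of its coordinates. Each edge joins two consecutive heights.
The \emph{slab} $[k,l]$ is the set of edges whose ends have heights in $[k,l]$, and $\cF_{[k,l]}$ is the $\sigma$-field it generates.
The edges below (resp.\ above) height $k$ are those of the slab $(-\infty,k]$ (resp.\ $[k,+\infty)$). These two sets are disjoint.
An automorphism $R$ of the lattice acts on configurations by $(R\omega)(Re)=\omega(e)$, and $\theta_z\omega$ is the configuration $\omega$ translated by $-z$.
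A function is \emph{local} if it depends on finitely many edges.

\paragraph{Regular vertices.}
Given $v\in\R^d$, a vertex $x_i$ of a path $(x_0,\dots,x_N)$ is \emph{$(\epsilon,m)$-regular} if
\[
\|x_{i'}-x_i-(i'-i)v\|\le\epsilon|i'-i|+m\qquad\text{for all }i'\in\{0,\dots,N\}.
\]

\begin{lemma}\label{l:regular}
There exist a vector $v$ with $h(v)>0$, whose coordinates are not all equal, and a map $\epsilon\mapsto m(\epsilon)$ such that the following holds.
Let $\epsilon_1,\epsilon_2\in(0,1)$. Let $\cA_N$ be the event that some open path of length $N$ from $0$ ends at height at least $h(v)N/2$ and has, for $i=1,2$, at most $\epsilon_iN$ vertices which are not $(\epsilon_i,m(\epsilon_i))$-regular. Then
\[
\limsup_{N\to\infty}\frac1N\log\P[\cA_N]=0.
\]
\end{lemma}

\begin{proof}
Let $\alpha^*\in(0,1]$ be the supremum of the $\alpha$ such that $\limsup N^{-1}\log\Pi_N(\alpha)=0$.
A path of length $N$ from $0$ has at most $(2N+1)^d$ possible ends.
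Hence, along a suitable sequence of values of $N$, there are vertices $y_N$ such that $y_N/N$ converges to a vector $v$ with $\|v\|\ge\alpha^*$, and such that an open path of length $N$ joins $0$ to $y_N$ with probability $e^{-o(N)}$.
The definition of $\alpha^*$ forces $\|v\|=\alpha^*$.
By symmetry we may assume that the coordinates of $v$ are non-negative. If they are all equal, we change the sign of one of them. As $d\ge3$, we have $h(v)>0$ in all cases.

Let $\epsilon\in(0,1)$. It suffices to find $m$ such that, except with exponentially small probability, every open path of length $N$ from $0$ to $y_N$ has at most $\epsilon N$ vertices which are not $(\epsilon,m)$-regular.
Fix $\delta\in(0,1)$ with $2\sqrt{5\delta}\le\epsilon^2/2$, and an integer $b$.
Cut the path into $\lfloor N/b\rfloor$ blocks of $b$ steps and a remainder. Let $bv_i$ be the displacement of the $i$-th block, and call this block fast if $\|v_i\|\ge\alpha^*+\delta$.
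Sum over the ends of the blocks and use the BK inequality. The probability that some open path from $0$ has a proportion at least $\delta$ of fast blocks is at most
\[
\big[(2b+1)^d\,\Pi_b(\alpha^*+\delta)^{\delta}\big]^{\lfloor N/b\rfloor}.
\]
We fix $b$ so large that the bracket is smaller than $1$.

If the proportion of fast blocks is smaller than $\delta$, the average of the $\|v_i\|^2$ is at most $(\alpha^*+\delta)^2+\delta\le\|v\|^2+4\delta$.
The average of the $v_i$ is $v+o(1)$. So for large $N$ the average of the $\|v_i-v\|^2$ is at most $5\delta$, and that of the $\|v_i-v\|$ is at most $\sqrt{5\delta}$.
By Lemma \ref{l:maximal}, a proportion at most $\epsilon/2$ of the blocks belong to an interval of blocks on which the average of $\|v_i-v\|$ exceeds $\epsilon$.
The vertices of all other blocks are $(\epsilon,5b)$-regular.
\end{proof}

\paragraph{Cone points.}
We fix $v$ and set $u=v/h(v)$, so that $h(u)=1$.
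A transposition $\sigma$ of two coordinates is \emph{admissible} if $\sigma v\ne v$.
We denote by $\nu_\sigma$ the difference of the two corresponding basis vectors and set $\phi_\sigma(x)=x\cdot\nu_\sigma$. Thus $\sigma x=x-\phi_\sigma(x)\nu_\sigma$.

Fix $\epsilon_1\le h(v)/(10^4d)$ so small that $h$ and all the $\phi_\sigma$ with $\sigma$ admissible vanish only at $0$ on the closed convex cone
\[
K=\bigcup_{r\ge0}B(rv,r\epsilon_1).
\]
Set $m=m(\epsilon_1)$. From now on, a \emph{constant} is a positive number which depends only on $d,v,\epsilon_1$ and $m$. The letters $c$ and $C$ denote constants whose values may change from line to line.

A vertex $x$ of a path is a \emph{cone point} if the later vertices are within distance $m$ of $x+K$ and the earlier vertices are within distance $m$ of $x-K$.
Every $(\epsilon_1,m)$-regular vertex is a cone point.
Fix an integer $r_0\ge m\sqrt d$. On $K$, the forms $h$ and $|\phi_\sigma|$ are bounded below by a constant times the norm. Hence there is a constant $\kappa$ such that the following holds for any cone point $x$ of any path.
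\begin{itemize}
\item[(K1)] The earlier vertices have height at most $h(x)+r_0$ and the later ones have height at least $h(x)-r_0$.
\item[(K2)] If $r\ge r_0$, the vertices $y$ of the path with $|h(y-x)|\le2r$ belong to $B(x,\kappa r)$.
\item[(K3)] If $\sigma$ is admissible, at most $C$ vertices $y$ of the path satisfy $\phi_\sigma(y)=\phi_\sigma(x)$.
\end{itemize}

\subsection{Turning a path}
\label{s:turn}

\subsubsection{Framework and result}

Let $\sigma$ be admissible and write $\phi=\phi_\sigma$. For $a\in\Z$, the reflection
\[
R_ay=y-(\phi(y)-a)\nu_\sigma
\]
is an automorphism of the lattice. It preserves heights, and $R_ay=x+\sigma(y-x)$ whenever $\phi(x)=a$.
To \emph{fold} a path at its vertex $x$ means to apply $R_{\phi(x)}$ to the part after $x$. The result is a walk, which may have self-intersections.

Let $w\ge r_0$, $n\ge16w$ and $t\in[n+4w,2n-w]$ be integers. Consider the tube
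\[
\Lambda=\{y\in\Z^d:\ 0\le h(y)\le3n+w,\ \|y-h(y)u\|\le w\}.
\]
The \emph{window} is the set of vertices of $\Lambda$ with height in $[t,t+w)$.
Let $\Gamma_t$ be the set of paths inside $\Lambda$, from $0$ to a vertex of height $3n$, which have cone points at $w/2$ or more of the heights in $[t,t+w)$.
Consider also the broken tube
\[
\Lambda_t=\big\{y\in\Z^d:\ 0\le h(y)\le3n+w,\ \big\|y-\min(h(y),t)\,u-(h(y)-t)_+\,\sigma u\big\|\le\kappa'w\big\}.
\]
By (K1), we can fix the constant $\kappa'$ so that any path of $\Gamma_t$, folded at a cone point in the window, stays inside $\Lambda_t$.

\begin{prop}\label{p:turn}
There is a constant $c$ such that the following holds for all $\sigma,w,n,t$ as above.
Let $V\ge0$ be a local function of the edges above height $0$. With $\max\emptyset=0$, set
\begin{align*}
W_t&=\max\{V(\theta_z\omega):\ z\text{ is the end of an open path of }\Gamma_t\},\\
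W'_t&=\max\{V(\sigma\theta_z\omega):\ h(z)=3n,\ z\text{ is connected to }0\text{ inside }\Lambda_t\}.
\end{align*}
Then $\E[W'_t\mid\cF_{[0,n]}]\ge c\,\E[W_t\mid\cF_{[0,n]}]$.
\end{prop}

The point is that $c$ does not depend on the ratio $n/w$.

\subsubsection{Proof of Proposition \ref{p:turn}}

We freeze the edges of the slab $[0,n]$, and in this proof $\P$ denotes the conditional law.
Fix $\lambda\ge0$ and set $\cS=\{W_t>\lambda\}$ and $\cT=\{W'_t>\lambda\}$.
It is enough to show that $\P[\cT]\ge c\,\P[\cS]$ and to integrate over $\lambda$.
We call \emph{connection} an open path inside $\Lambda_t$ from $0$ to a vertex $z$ of height $3n$ such that $V(\sigma\theta_z\omega)>\lambda$. Thus $\cT$ is the event that a connection exists.

\paragraph{Slabs and corners.}
Set $r_k=2^kr_0$ and let $\bar k$ be the smallest $k$ such that $r_k\ge w$. Then $r_{\bar k}<2w$.
For $x$ in the window and $0\le k\le\bar k$, define the slab
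\[
I_k(x)=\big[(q-1)r_k,(q+2)r_k\big]\qquad\text{where }q=\lfloor h(x)/r_k\rfloor .
\]
It contains $[h(x)-r_k,h(x)+r_k]$ and is contained in $[h(x)-2r_k,h(x)+2r_k]$.
So these slabs increase with $k$, and they are all contained in $[n,3n]$.

Let $K^*=(-K)\cup\sigma K$, and let $\cR(x,r)$ be the set of points within distance $r$ of $x+K^*$.
The signs of $h$ and $\phi$ show that $K^*\cap(-K^*)=\{0\}$. By compactness, there is a constant $\eta$ such that
\begin{equation}\label{e:bent}
\max\big({\rm dist}(y,K^*),{\rm dist}(-y,K^*)\big)\ge\eta\|y\|\qquad\text{for all }y\in\R^d.
\end{equation}
Fix a constant $M>\max\big(2\|u\|+4,(1+4\kappa)/\eta\big)$. The diameter of the window is then at most $Mw/2$.
A vertex $x$ of the window is a \emph{$k$-corner} of a configuration if:
\begin{enumerate}
\item there is a connection inside $\cR(x,Mr_k)$;
\item for each $l\in(k,\bar k]$, every connection inside $\cR(x,Mr_l)$ meets $B(x,\kappa r_l)$.
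\end{enumerate}

\begin{claim}\label{c:unique}
Two $k$-corners of the same configuration are at distance less than $M^2r_k$.
\end{claim}

\begin{proof}
Suppose that $x$ and $y$ are $k$-corners and that $\rho=\|x-y\|\ge M^2r_k$.
Let $l$ be the smallest integer such that $Mr_l\ge2\rho$. Then $k<l\le\bar k$ and $r_l\le4\rho/M$.
There is a connection inside $\cR(y,Mr_k)$, and this set is contained in $\cR(x,Mr_l)$. So this connection meets $B(x,\kappa r_l)$. Therefore
\[
{\rm dist}(x-y,K^*)\le Mr_k+\kappa r_l\le(1+4\kappa)\rho/M<\eta\rho .
\]
The same bound holds for $y-x$, which contradicts \eqref{e:bent}.
\end{proof}

For $a\in\Z$ and a slab $I\subset[n,3n]$, let $\cC_{a,k,I}$ be the event that there is a $k$-corner $x$ with $\phi(x)=a$ and $I_k(x)=I$. This event implies $\cT$.
By Claim \ref{c:unique}, the $k$-corners of a configuration give at most $Cr_k$ values of $a$ and at most $C$ slabs $I$. Hence
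\begin{equation}\label{e:count}
\sum_{k=0}^{\bar k}\sum_{a,I}\P[\cC_{a,k,I}]\le\sum_{k=0}^{\bar k}Cr_k\,\P[\cT]\le Cw\,\P[\cT].
\end{equation}

\paragraph{Resampling.}
Order the finite set $\Gamma_t$. On $\cS$, let $\gamma$ be the first path of $\Gamma_t$ which is open and whose end $z$ satisfies $V(\theta_z\omega)>\lambda$.
Let $\cS_a$ be the event that $\cS$ occurs and that $\gamma$ has a cone point $x$ in the window with $\phi(x)=a$. By (K3),
\begin{equation}\label{e:choices}
\sum_a\P[\cS_a]\ge cw\,\P[\cS].
\end{equation}
In view of \eqref{e:count} and \eqref{e:choices}, the next claim ends the proof of the proposition.

\begin{claim}\label{c:resample}
For every $a\in\Z$, we have $c\,\P[\cS_a]\le\sum_{k,I}\P[\cC_{a,k,I}]$.
\end{claim}

\begin{proof}
On $\cS_a$, let $x$ be the first cone point of $\gamma$ in the window with $\phi(x)=a$, and write $I_k=I_k(x)$.
We first construct a configuration $\xi$ on the slab $[n,3n]$ such that:
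\begin{itemize}
\item[(a)] $\omega(e)\le\xi(e)$ for every edge $e$ of this slab which is not on $\gamma$;
\item[(b)] for each $k$, given $\gamma$ and the restriction of $\omega$ to the complement of $I_k$, the restriction of $\xi$ to $I_k$ is i.i.d.\ with parameter $p_c$.
\end{itemize}
Condition on $\gamma$ and on the edges outside $[n,3n]$. The latter determine which ends $z$ satisfy $V(\theta_z\omega)>\lambda$.
The remaining edges off $\gamma$ are then i.i.d.\ conditioned on a decreasing event, namely that no earlier path of $\Gamma_t$ with such an end is open. This event involves only edges of $\Lambda$.
Sample the edges of $\Lambda$ in $[n,3n]$ one at a time, in an order such that, for every $k$, the edges outside $I_k$ come before those of $I_k$.
For each edge use a new uniform variable on $[0,1]$. Set $\omega(e)=1$ if it is smaller than the conditional probability that $e$ is open, and set $\xi(e)=1$ if it is smaller than $p_c$.
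By the Harris inequality, this conditional probability is at most $p_c$ off $\gamma$.
On the other edges of the slab, set $\xi=\omega$. Then (a) and (b) hold.

Let $\hat\omega$ be equal to $\omega$ below height $h(x)$ and to $R_a\omega$ above height $h(x)$. Define $\hat\xi$ from $\xi$ in the same way.
Let $\omega_k$ be equal to $\hat\xi$ on $I_k$ and to $\hat\omega$ elsewhere.
Let $\cL_k$ be the event that $\omega_k$ has a connection inside $\cR(x,Mr_k)$.

The fold of $\gamma$ at $x$ stays inside $\Lambda_t\cap\cR(x,m)$. By (K1), its edges outside $I_0$ are open in $\omega_0$. By (K2), it has at most $C$ edges in $I_0$.
Moreover, if $z$ is the end of $\gamma$, then $V(\sigma\theta_{R_az}\omega_0)=V(\theta_z\omega)>\lambda$.
So (b) gives
\begin{equation}\label{e:base}
\P[\cS_a\cap\cL_0]\ge p_c^{\,C}\,\P[\cS_a].
\end{equation}

On $\cS_a\cap\cL_0$, let $k\le\bar k$ be the largest index such that $\cL_k$ occurs. We check that $x$ is a $k$-corner of $\omega_k$.
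Let $l\in(k,\bar k]$. The configurations $\omega_k$ and $\omega_l$ agree outside $I_l$, and in particular above height $3n$.
By (a), if an edge $e$ is open in $\omega_k$ and closed in $\omega_l$, then $e$ or $R_ae$ is an edge of $\gamma$ in $I_l$. By (K2), $e$ then lies in $B(x,\kappa r_l)$.
A connection of $\omega_k$ inside $\cR(x,Mr_l)$ avoiding this ball would thus be a connection of $\omega_l$. This is impossible, since $\cL_l$ fails. We have shown that
\begin{equation}\label{e:union}
\P[\cS_a\cap\cL_0]\le\sum_{k,I}\P\big[\cS_a,\ I_k=I,\ \omega_k\in\cC_{a,k,I}\big].
\end{equation}

Fix $k$ and $I$. Let $\omega'$ be equal to $\omega$ below $I$, to $R_a\omega$ above $I$, and to an independent percolation configuration on $I$.
Since $a$ and $I$ are deterministic, $\omega'$ has law $\P$.
On the event $\cS_a\cap\{I_k=I\}$, which is determined by $\gamma$, property (b) shows that $\omega_k$ and $\omega'$ have the same conditional law given $\gamma$ and $\omega$ outside $I$.
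So each term in \eqref{e:union} is at most $\P[\omega'\in\cC_{a,k,I}]=\P[\cC_{a,k,I}]$. With \eqref{e:base}, this proves the claim.
\end{proof}

\subsection{Entropy of the configuration seen from the path}
\label{s:entropy}

Let $\epsilon_2\in(0,\epsilon_1]$ and an integer $n^*$ be given. They will be chosen in Section \ref{s:arms}.
By Lemma \ref{l:regular}, there is $N$ such that, with $\bar h=\lfloor h(v)N/2\rfloor$,
\begin{equation}\label{e:N}
n^*\log(1/\P[\cA_N])\le N\qquad\text{and}\qquad\bar h\ge4dn^*.
\end{equation}
Write $\P_N=\P[\,\cdot\mid\cA_N]$. Let $\pi^*$ be the first path, in some fixed order, which realizes $\cA_N$.
For $0\le k\le\bar h$, let $X_k$ be the last vertex of $\pi^*$ with height $k$. These vertices are visited in increasing order of $k$, and after $X_k$ the path stays higher than $k$.

For an integer $b\ge1$, let $[x]_b$ be the vertex with the same height as $x$ whose first $d-1$ coordinates are those of $x$ rounded down to multiples of $b$.
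Let $\Q_b$ be the law of $\theta_{[X_k]_b}\omega$, where $\omega$ has law $\P_N$ and $k$ is independent and uniform on $\{0,\dots,\bar h\}$. Set $\Q=\Q_1$.
Let $\Psi_n$ be the set of positive local $\cF_{[0,n]}$-measurable functions $\psi$ with $\E[\psi]\le1$. Define
\[
H(n)=\sup_{\psi\in\Psi_n}\Q[\log\psi].
\]
This is the relative entropy of $\Q$ with respect to $\P$ on the slab $[0,n]$. It is non-negative and non-decreasing in $n$.

\begin{lemma}\label{l:entropy}
\begin{enumerate}
\item If $1\le b\le n\le n^*$ and $\psi\in\Psi_n$, then $\Q_b[\log\psi]\le(d-1)\log(n/b)+C$. In particular $H(n)\le(d-1)\log n+C$.
\item Let $4n\le n^*$ and let $W\ge0$ be local and $\cF_{[0,4n]}$-measurable. With $0/0=0$,
\[
\Q\left[\log\Big(1+\frac{W}{\E[W\mid\cF_{[0,n]}]}\Big)\right]\le H(4n)-H(n)+\log2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\in\Z^{d-1}$, let $\rho(y)=e^{-b\|y\|/n}/Z$, where $Z\le C(n/b)^{d-1}$ is the normalizing constant.
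Fix $k_0\in\{0,\dots,n-1\}$ and let $k_i=k_0+in$, for $0\le i<q$, be the corresponding heights in $[0,\bar h]$.
Denote by $z_i(y)$ the vertex of height $k_i$ whose first $d-1$ coordinates are given by $by$. With $y_{-1}=0$, set
\[
Y=\sum_{y_0,\dots,y_{q-1}}\ \prod_{i=0}^{q-1}\rho(y_i-y_{i-1})\,\psi(\theta_{z_i(y_i)}\omega).
\]
The slabs $[k_i,k_i+n]$ are disjoint, so $\E[Y]\le1$. By Jensen's inequality and \eqref{e:N}, $\E_N[\log Y]\le\log(1/\P[\cA_N])\le N/n$.
Keep only the term in which $z_i(y_i)=[X_{k_i}]_b$ for all $i$. As $\pi^*$ has length $N$, it satisfies $\sum_ib\|y_i-y_{i-1}\|\le N+Cbq$. Hence
\[
\sum_{i=0}^{q-1}\E_N\big[\log\psi(\theta_{[X_{k_i}]_b}\omega)\big]\le\frac{2N}n+q\big((d-1)\log(n/b)+C\big).
\]
Summing over $k_0$ and dividing by $\bar h+1\ge h(v)N/2$ gives the first item.

For the second one, let $\psi'=\frac12\big(1+W/\E[W\mid\cF_{[0,n]}]\big)$. If $\psi\in\Psi_n$, then $\psi\psi'\in\Psi_{4n}$, so $\Q[\log\psi]+\Q[\log\psi']\le H(4n)$. Take the supremum over $\psi$.
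\end{proof}

\subsection{Lower bound on the probability of nested arms}
\label{s:arms}

\subsubsection{Framework and result}

Let $L\ge16$ be a power of $4$, let $n_0$ be a positive integer, and set $n_j=n_0L^j$.
Let $\kappa_1$ be a constant, which is fixed in the proof of Claim \ref{c:recursion}.
Let $e$ be a vector obtained from $u$ by permuting coordinates. For $j\ge1$, let $A_j^e(x)$ be the event that $x$ is connected to a vertex of height $h(x)+n_j$ inside
\begin{equation}\label{e:tube}
\{y:\ 0\le h(y-x)\le n_j,\ \|y-x-h(y-x)e\|\le\kappa_1n_{j-1}\}.
\end{equation}
Let $F_0(x)$ be the sure event, and set
\[
F_j(x)=F_{j-1}(x)\cap\bigcup_eA_j^e(x),\qquad f_j=\P[F_j(0)].
\]
So $F_j(x)$ asks for a narrow upward arm from $x$ at each of the scales $n_1,\dots,n_j$.
The event $F_j^-(x)$, which asks for downward arms, is the image of $F_j(x)$ under the central symmetry about $x$. It also has probability $f_j$.

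\begin{prop}\label{p:arms}
There is a constant $C_0$ such that, for every $L$ as above, there exist $n_0\ge d$ and $J\ge1$ with $f_J\ge C_0^{-J}$.
\end{prop}

\subsubsection{Proof of Proposition \ref{p:arms}}

For the moment, $J\ge1$ and $n_0\ge r_0$ are arbitrary.

\paragraph{The successive turns.}
The admissible transpositions form a connected graph on $\{1,\dots,d\}$, since the coordinates of $v$ are not all equal.
A spanning tree provides admissible transpositions $\sigma_1,\dots,\sigma_{d-1}$ whose vectors $\nu_i=\nu_{\sigma_i}$ are linearly independent.
Let $G_i$ be the span of $\nu_1,\dots,\nu_i$, with $G_0=\{0\}$. Then $\sigma_iG_{i-1}\subset G_i$ and $\nu_i\notin\sigma_iG_{i-1}$. Moreover $u-\sigma_iu$ is a non-zero multiple of $\nu_i$.

We use $S=(d-1)J$ stages, numbered from the end of the path backwards.
For $1\le s\le S$, write $s=(j-1)(d-1)+i$ with $1\le i\le d-1$, and set $j(s)=j$. Set $j(0)=0$.
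At stage $s$ we use the objects of Section \ref{s:turn} with
\[
\sigma=\sigma_i,\qquad n=n_j,\qquad w=n_{j-1},\qquad t\in\{n+4w,n+5w,\dots,2n-w\}.
\]
There are $L-4$ values of $t$. Let $Z_t$ be the set of vertices of $\Lambda_t$ with height $3n$.

We define by induction a height $D_s$, a region $U_s$ and a set of ends $E_s$.
Let $D_0=n_0$, let $U_0$ be the set of vertices of $B(0,(\|u\|+1)n_0)$ with height in $[0,n_0]$, and let $E_0$ be the set of those with height $n_0$. For $s\ge1$, set
\[
D_s=D_{s-1}+3n,\qquad U_s=\bigcup_t\big(\Lambda_t\cup(Z_t+\sigma U_{s-1})\big),\qquad E_s=\bigcup_t(Z_t+\sigma E_{s-1}).
\]
We have $n_{j(s)}\le D_s\le6dn_{j(s)}$. The heights in $U_s$ belong to $[0,D_s]$, the set $E_s\subset U_s$ is at height $D_s$, and $U_s\subset B(0,Cn_{j(s)})$.

The set $Z_t$ is within distance $\kappa'w$ of $3n\sigma u+t(u-\sigma u)$.
By induction on $i$, it follows that $E_{s-1}$ is within distance $Cw$ of a translate of $G_{i-1}$, and $E_s$ within distance $Cw$ of a translate of $G_i$.
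Therefore $Z_t+\sigma E_{s-1}$ is within distance $Cw$ of $y+t(u-\sigma u)+\sigma G_{i-1}$, where $y$ does not depend on $t$.
The values of $t$ are spaced by $w$ and $u-\sigma u\notin\sigma G_{i-1}$. Hence
\begin{equation}\label{e:overlap}
\text{each vertex belongs to at most $C$ of the sets }Z_t+\sigma E_{s-1}.
\end{equation}

Let $Y_s$ be the number of vertices $x\in E_s$ which are connected to $0$ inside $U_s$ and for which $F^-_{j(s)}(x)$ occurs. It is a local function of the slab $[0,D_s]$. Set
\[
V_s=\E\big[Y_s\mid\cF_{[0,n_{j(s)}]}\big].
\]
For $s\ge1$, define $W_t$ and $W'_t$ as in Proposition \ref{p:turn} with $V=V_{s-1}$, and set
\[
W^{(s)}=\sum_tW_t,\qquad\Delta_s=\log\Big(1+\frac{W^{(s)}}{\E[W^{(s)}\mid\cF_{[0,n]}]}\Big).
\]
Note that $W^{(s)}$ is local and $\cF_{[0,4n]}$-measurable.

\begin{claim}\label{c:recursion}
For $1\le s\le S$, we have $V_s\ge c\,e^{-\Delta_s}\,W^{(s)}$.
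\end{claim}

\begin{proof}
Let $\cF'=\cF_{[0,3n+n_{j(s-1)}]}$. For each $t$ such that $W'_t>0$, choose $z_t\in Z_t$ achieving the maximum in the definition of $W'_t$. Since $w\le n_{j(s-1)}$, this choice can be made $\cF'$-measurable.

Let $x'$ be counted by $Y_{s-1}(\sigma\theta_{z_t}\omega)$. We check that $x=z_t+\sigma x'$ is counted by $Y_s$.
It belongs to $E_s$, it is connected to $0$ inside $\Lambda_t\cup(z_t+\sigma U_{s-1})$, and $F^-_{j(s-1)}(x)$ occurs. If $i\ge2$, nothing more is needed.
If $i=1$, we also need a downward arm from $x$ at scale $n_j=n$.
Follow the open path from $x$ to $0$ until it first reaches height $h(x)-n$. This path is never higher than $x$, and $h(x)-n\ge2n\ge t$.
As $U_{s-1}\subset B(0,Cw)$ when $i=1$, the vertices $y$ of this portion satisfy $\|y-x-h(y-x)\sigma u\|\le Cw$.
We take this last constant as $\kappa_1$. Then $F_j^-(x)$ occurs.

By \eqref{e:overlap}, $Y_s\ge c\sum_tY_{s-1}(\sigma\theta_{z_t}\omega)$, where the sum runs over the $t$ with $W'_t>0$. The conditional expectation of the term of index $t$ given $\cF'$ is $W'_t$. Proposition \ref{p:turn} now gives
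\[
V_s\ge c\sum_t\E[W'_t\mid\cF_{[0,n]}]\ge c\,\E[W^{(s)}\mid\cF_{[0,n]}]\ge c\,e^{-\Delta_s}W^{(s)}.\qedhere
\]
\end{proof}

\paragraph{Following the straight path.}
We now work in the setting of Section \ref{s:entropy}, with $n^*\ge4n_J$. By \eqref{e:N}, $\bar h\ge2D_S$.
Let $\omega$ have law $\P_N$ and let $k^*$ be independent and uniform on $\{D_S,\dots,\bar h\}$. Set $o_s=X_{k^*-D_s}$ for $0\le s\le S$.
The law of $\theta_{o_s}\omega$ is at most $2\Q$.

Call a height bad if $\pi^*$ has no cone point at this height. Write $m_2=m(\epsilon_2)$. Let $\cG$ be the event that:
\begin{itemize}
\item $\pi^*$ has an $(\epsilon_2,m_2)$-regular vertex at height $k^*$;
\item for every integer $r\in[0,D_S]$, the proportion of bad heights in $[k^*-r,k^*]$ is at most $1/(100d)$.
\end{itemize}
The path visits every height in $[0,\bar h]$. So the first condition excludes at most $\epsilon_2N$ values of $k^*$, and there are at most $\epsilon_1N$ bad heights.
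By Lemma \ref{l:maximal}, the second condition excludes at most $200d\epsilon_1N$ values.
Since $k^*$ takes at least $h(v)N/4$ values, the choice of $\epsilon_1$ ensures that $\cG$ has probability at least $3/4$.

\begin{claim}\label{c:follow}
For each $L$, one can choose $\epsilon_2$ and an integer $\bar n\ge\max(r_0,d)$ such that the following holds whenever $n_0\ge\bar n$. On $\cG$, we have $V_0(\theta_{o_0}\omega)\ge1$ and
\[
W^{(s)}(\theta_{o_s}\omega)\ge\frac L2\,V_{s-1}(\theta_{o_{s-1}}\omega)\qquad\text{for }1\le s\le S.
\]
\end{claim}

\begin{proof}
Write $\pi^*=(x_0,\dots,x_N)$ and let $x_{l^*}$ be a regular vertex at height $k^*$, as in the definition of $\cG$.
Then $x_l=x_{l^*}+(l-l^*)v+e_l$ with $\|e_l\|\le\epsilon_2|l-l^*|+m_2$.
Taking heights and using $\epsilon_2\sqrt d\le h(v)/2$, we get $|l-l^*|\le C(|h(x_l)-k^*|+m_2)$.
So, on any portion of $\pi^*$ whose two ends have heights in $[k^*-D_s,k^*]$,
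\[
\|e_l\|\le C(\epsilon_2n_{j(s)}+m_2).
\]
We choose $\epsilon_2$, and then $\bar n$, so that the right-hand side is at most $\frac12(1+\sqrt d\,\|u\|+\sqrt d)^{-1}n_{j(s)}/L$.

Let $s\ge1$ and let $y$ be a vertex of the portion from $o_s$ to $o_{s-1}$. The previous bound gives
\[
\|y-o_s-h(y-o_s)u\|\le w\qquad\text{and}\qquad h(y)\le h(o_{s-1})+w .
\]
Moreover $h(y)\ge h(o_s)$. So this portion, translated by $-o_s$, is a path inside $\Lambda$ from $0$ to height $3n$.
Among the heights in $[k^*-D_s,k^*]$, at most $7n/100$ are bad. Hence at most $14L/100$ of the $L-4$ windows contain more than $w/2$ bad heights.
The translated portion thus belongs to $\Gamma_t$ for at least $L/2$ values of $t$, which proves the inequality.
In the same way, the portion from $o_0$ to the next vertex of height $k^*$, translated by $-o_0$, joins $0$ to $E_0$ inside $U_0$. So $V_0(\theta_{o_0}\omega)\ge1$.
\end{proof}

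Claims \ref{c:recursion} and \ref{c:follow} show that, on $\cG$,
\begin{equation}\label{e:product}
V_S(\theta_{o_S}\omega)\ge(cL)^S\exp\Big(-\sum_{s=1}^S\Delta_s(\theta_{o_s}\omega)\Big).
\end{equation}

\paragraph{Choice of the scales.}
Given $L$, take $\epsilon_2$ and $\bar n$ from Claim \ref{c:follow}. Fix $J\ge\log(\bar nL)$ and $n^*=\bar nL^{J+1}$, and then $N$ as in \eqref{e:N}.
We choose $n_0$ among the numbers $4^a\bar n$ with $0\le a<\log_4L$. For each of them, $4n_J\le n^*$.
The sum over all these choices of $\sum_{j=1}^J(H(4n_j)-H(n_j))$ is telescopic. By Lemma \ref{l:entropy}, it is at most $H(n^*)\le CJ\log L$.
Hence for some choice of $n_0$,
\[
\sum_{j=1}^J\big(H(4n_j)-H(n_j)\big)\le CJ .
\]
By the second item of Lemma \ref{l:entropy}, the sum in \eqref{e:product} then has expectation at most $CJ$.
Its terms are non-negative, so it is at most $4CJ$ with probability at least $3/4$.
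Therefore, for a suitable constant $C$ and $\lambda=C^{-J}L^{(d-1)J}$, we have $V_S(\theta_{o_S}\omega)\ge\lambda$ with probability at least $1/2$. This gives $\Q[V_S\ge\lambda]\ge1/4$.

\paragraph{Conclusion.}
Let $\cE\in\cF_{[0,n_J]}$ be the event that $V_S(\theta_z\omega)\ge\lambda$ for some vertex $z$ of height $0$ whose first $d-1$ coordinates belong to $[0,n_J)$.
Then $\Q_{n_J}[\cE]\ge1/4$. Apply the first item of Lemma \ref{l:entropy} with $b=n=n_J$ and $\psi=\frac12(1+\1_{\cE}/\P[\cE])$. We obtain
\[
\tfrac14\log(1/\P[\cE])-\log2\le C,
\]
that is, $\P[\cE]\ge c$.
On $\cE$, choose such a vertex $z$ in an $\cF_{[0,n_J]}$-measurable way. The conditional expectation of $Y_S(\theta_z\omega)$ is then at least $\lambda$.
This variable counts vertices $x$ for which $F_J^-(x)$ occurs, and they all belong to a deterministic set of cardinality at most $Cn_J^{d-1}$. So
\[
Cn_J^{d-1}f_J\ge\lambda\,\P[\cE].
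\]
Finally $n_J^{d-1}=n_0^{d-1}L^{(d-1)J}$ and $n_0\le\bar nL\le e^J$. This yields $f_J\ge C_0^{-J}$ for a constant $C_0$. \qed

\subsection{From nested arms to an infinite cluster}
\label{s:blocks}

Let $L>C_0^4$ be a large power of $4$, and take $n_0$ and $J$ from Proposition \ref{p:arms}.
Let $j$ maximize $L^{j/4}f_j$ over $\{0,\dots,J\}$. Since $L^{J/4}f_J>1=f_0$, we have $j\ge1$.
The events $F_i(0)$ are local, so their probabilities are continuous in $p$. We can thus fix $p<p_c$ such that, under $\P_p$,
\begin{equation}\label{e:record}
f_i\le2L^{(j-i)/4}f_j\qquad\text{for }0\le i\le j .
\end{equation}
From now on, $\P$ and the $f_i$ refer to this parameter $p$.

\begin{prop}\label{p:percolation}
If $L$ is larger than some constant, there is an infinite open cluster with positive $\P_p$-probability.
\end{prop}

Set $n=n_j$, $w=n_{j-1}$ and $u'=\sigma_1u$. Consider the linear forms
\[
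g=\tfrac12\big(h+\phi_{\sigma_1}/\phi_{\sigma_1}(u)\big)\qquad\text{and}\qquad g'=h-g .
\]
They satisfy $g(u)=g'(u')=1$ and $g(u')=g'(u)=0$.
For $e\in\{u,u'\}$, set $F^e(x)=F_{j-1}(x)\cap A_j^e(x)$. By symmetry, these events all have the same probability $f$, and $f\ge f_j/d!$.
There is a constant $\kappa_2$ such that $F^{u'}(x)$ depends only on edges of the slab $[h(x),h(x)+n]$ whose ends $y$ satisfy $|g(y-x)|\le\kappa_2w$, and such that this last inequality holds in the whole tube \eqref{e:tube} with $e=u'$. The same is true for $F^u(x)$ and $g'$.
A \emph{$g$-cell} is a set of the form $\{qw\le g<(q+1)w\}$ with $q\in\Z$.

\begin{lemma}\label{l:launch}
Let $k_0\in\Z$ and $\ell\ge1$. Let $A$ be a random set of at most $\ell$ vertices of height at least $k_0$, with at most one vertex at each height and at most $w$ vertices in each $g$-cell.
Assume that, for every $x$, the event $\{x\in A\}$ depends only on the edges below height $h(x)$.
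Then, given the edges below height $k_0$, the probability that $|A|=\ell$ and that $F^{u'}(x)$ fails for all $x\in A$ is at most $CL^{-1/2}n/\ell$.
The same holds with $g'$ and $u$ in place of $g$ and $u'$.
\end{lemma}

\begin{proof}
All expectations below are conditional on the edges below height $k_0$.
Set $\zeta_x=\1_{F^{u'}(x)}-f$ and $Z=\sum_{x\in A}\zeta_x$. On the event of the lemma, $Z=-\ell f$. We bound $\E[Z^2]$.
The diagonal terms contribute at most $\ell f$.

Let $x$ and $y$ satisfy $h(x)-h(y)=k\ge1$. The variable $\zeta_x$ is centered and independent of the edges below height $h(x)$.
If $|g(x-y)|>2\kappa_2w$, it is independent of these edges and $\zeta_y$ together, so $\E[\1_{x,y\in A}\zeta_x\zeta_y]=0$.
In general, let $i(k)$ be the largest $i\le j-1$ such that $n_i\le k$, with $i(k)=0$ if there is none.
The event $F^{u'}(y)$ implies $F_{i(k)}(y)$, which depends only on edges below height $h(x)$. Hence
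\[
\E[\1_{x,y\in A}\zeta_x\zeta_y]=\E[\1_{x,y\in A}\,\zeta_x\,\1_{F^{u'}(y)}]\le f\,\E[\1_{x,y\in A}\1_{F_{i(k)}(y)}].
\]
For a given $y$, at most $Cw$ vertices $x\in A$ satisfy $|g(x-y)|\le2\kappa_2w$, and their heights are distinct.
The events $F_{i(k)}(y)$ decrease with $k$ and are independent of $\{y\in A\}$. Since $f_{i(1)}=1$, we obtain
\[
\E[Z^2]\le3\ell f\sum_{k=1}^{\lceil Cw\rceil}f_{i(k)}\le C\ell f\Big(\sum_{i=0}^{j-2}n_{i+1}f_i+wf_{j-1}\Big)\le C\ell f\,nf_jL^{-1/2},
\]
where the last step uses \eqref{e:record}. We conclude by Markov's inequality and $f_j\le d!\,f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:percolation}]
Set $\rho=n/32$ and $\ell=\lfloor\rho/(8\kappa_2+8)\rfloor$. For large $L$, we have $\kappa_2w\le\rho/8$ and $\ell\ge cn$.

\paragraph{Sites.}
The \emph{main sites} are the points $q(2,1)+q'(1,2)$ with $q,q'\in\N$.
Each main site $\mathbf s$ has two \emph{auxiliary sites}, $\mathbf s+(0,1)$ and $\mathbf s+(0,2)$, of which it is the parent.
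In turn, $\mathbf s+(0,1)$ is a parent of $\mathbf s+(2,1)$, and $\mathbf s+(0,2)$ is a parent of $\mathbf s+(1,2)$.
The box of a main site $(a,a')$ is
\[
\{y:\ |g(y)-8a\rho|\le\rho/2,\ |g'(y)-8a'\rho|\le\rho\}.
\]
For an auxiliary site, the bounds $\rho/2$ and $\rho$ are exchanged.

We select vertices in each box, by induction on $a+a'$.
A vertex $y$ in the box of a main site is a \emph{candidate} if it is connected to a selected vertex $x$ of a parent by an open path which stays in the tube defining $A_j^u(x)$ and is never higher than $y$.
For the site $(0,0)$, the candidates are instead the vertices $y$ of the box with $\|y-h(y)u\|\le w$.
We scan the heights in increasing order. At each height we select, by a fixed rule, one candidate whose $g$-cell contains fewer than $w$ vertices already selected for this site, if there is such a candidate. We stop if $\ell$ vertices have been selected, and the site is then \emph{complete}.
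A main site is \emph{bad} if it is complete and $F^{u'}(y)$ fails for all its selected vertices $y$.
For auxiliary sites the definitions are the same, after exchanging $u$ with $u'$ and $g$ with $g'$.

\paragraph{Propagation.}
If a site has a parent which is complete and not bad, then it is complete. We check this for a main site $(a,a')$, the other case being symmetric.
Some selected vertex $x$ of the parent satisfies $A_j^u(x)$. For $1\le k\le n$, let $y_k$ be the first vertex of height $h(x)+k$ on the corresponding arm. Then
\[
|g'(y_k)-g'(x)|\le\kappa_2w\qquad\text{and}\qquad|g(y_k)-g(x)-k|\le\kappa_2w .
\]
We have $|g'(x)-8a'\rho|\le\rho/2$ and $7\rho\le8a\rho-g(x)\le17\rho$. So at least $\rho/2$ of the $y_k$ are candidates, and each $g$-cell contains at most $(2\kappa_2+2)w$ of them.
If the site were not complete, at least $\rho/4$ of these candidates would be at heights where nothing is selected. They would then lie in cells containing $w$ selected vertices. This gives at least $\rho/(8\kappa_2+8)\ge\ell$ selected vertices, a contradiction.
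The site $(0,0)$ is complete by the same argument, applied to vertices $y_k$ of height $k$ closest to $ku$ (here we use $w\ge d$).

\paragraph{Bad sites are rare.}
Let $k_0=\lfloor8(a+a')\rho-2\rho\rfloor$. The box of $(a,a')$ is above height $k_0$ and those of its parents are below.
By Lemma \ref{l:launch}, given the edges below height $k_0$, the site is bad with probability at most $\epsilon=CL^{-1/2}$.
Under this conditioning, whether it is bad depends only on edges of the slab $[k_0,k_0+2n]$ whose ends satisfy $|g-g'-8(a-a')\rho|\le Cn$.
From any finite set $\mathbf U$ of sites we can extract at least $c|\mathbf U|$ sites whose sums $a+a'$ are congruent modulo $9$, and such that those with the same sum use disjoint sets of edges.
Conditioning successively on the rows, we find that all sites of $\mathbf U$ are bad with probability at most $\epsilon^{c|\mathbf U|}$.

Call a main site closed if it or one of its auxiliary sites is bad. Any $q$ given main sites are all closed with probability at most $(3\epsilon^c)^q$.
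For large $L$, Lemma \ref{l:contour} shows that with positive probability there is an infinite sequence of non-closed main sites starting from $(0,0)$, with steps $(2,1)$ or $(1,2)$.
All these sites are complete. Their selected vertices have unbounded heights, and each of them is connected to one of the $\ell$ selected vertices of $(0,0)$. So one of the latter belongs to an infinite cluster.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

The constants above do not depend on $L$, so we can choose $L$ large enough for Proposition \ref{p:percolation} to apply.
We get an infinite cluster at a parameter $p<p_c$, which is impossible.
The assumption made at the beginning of Section \ref{s:speed} is therefore false. \qed

\section{Proofs of the main results}
\label{s:proofs}

\subsection{Proof of Theorem \ref{t:uniform}}

Set $\alpha=1/A$. Let $\mathcal B_N(r)$ be the event that some path of length $N$ from $0$, with at most $r$ closed edges, ends at distance at least $\alpha N$ from $0$.
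Let $0<\delta<(1-p_c)/2$. We use the standard monotone coupling of the measures $\P_p$ twice; see \cite[Sections 2.5 and 2.6]{Grimmett} for such comparisons.
Given the configuration at $p_c+\delta$, any $r$ closed edges all become open at $p_c+2\delta$ with probability at least $\delta^r$.
Given the configuration at $p_c+2\delta$, any $N$ open edges are all open at $p_c$ with probability $(1+2\delta/p_c)^{-N}$.
Therefore, for all $p\le p_c+\delta$,
\begin{equation}\label{e:sprinkle}
\P_p[\mathcal B_N(\delta N)]\le\delta^{-\delta N}\,\P_{p_c+2\delta}[\mathcal B_N(0)]\le\delta^{-\delta N}(1+2\delta/p_c)^N\,\Pi_N(\alpha).
\end{equation}
By Theorem \ref{t:main}, we can fix $\delta=\delta(d,A)$ so that the right-hand side is summable in $N$.

Declare an edge open if $\tau_e<b$. By the Borel--Cantelli lemma, almost surely $\mathcal B_N(\delta N)$ fails for all large $N$.
A path from $0$ to $x$ of length $N\le A\|x\|$ satisfies $N\ge\|x\|\ge\alpha N$.
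If $x$ is far enough, it thus has more than $\delta N$ closed edges, and its time is at least $\delta b\|x\|$. \qed

\subsection{Proof of Theorem \ref{t:critical}}

Let $A>0$ and take $\delta$ from Theorem \ref{t:uniform}.
Since $F(\{0\})=p_c$, there is $b>0$ such that $F([0,b))\le p_c+\delta$.
By Theorem \ref{t:shape}, almost surely $T(0,x)<\delta b\|x\|$ for all $x$ far enough.
By Theorem \ref{t:uniform}, for all $x$ far enough no geodesic from $0$ to $x$ has length at most $A\|x\|$. Let $A$ tend to infinity along the integers. \qed

\subsection{Proofs of Corollaries \ref{c:bernoulli} and \ref{c:chemical}}

Let $A>0$ and take $\delta$ from Theorem \ref{t:uniform}. Let $F=p\delta_0+(1-p)\delta_1$ with $p\le p_c+\delta$, so that the theorem applies with $b=1$.

The time constant $\mu_F(e_1)$ is continuous in $F$ for weak convergence (see \cite{CoxKesten} and \cite[Theorem 6.9]{Kesten}), and it vanishes at $p=p_c$.
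So if $p$ is close enough to $p_c$, then $\mu_F(x)\le\sqrt d\,\mu_F(e_1)\|x\|\le\delta\|x\|/2$ for all $x$.
Corollary \ref{c:bernoulli} now follows from Theorems \ref{t:shape} and \ref{t:uniform}, as in the previous proof.

For Corollary \ref{c:chemical}, let $p\in(p_c,p_c+\delta]$ and call open the edges with $\tau_e=0$.
Open paths have time $0$. So almost surely, for all $x$ far enough, every open path from $0$ to $x$ is longer than $A\|x\|$.
Since the infinite cluster has vertices arbitrarily far in a neighbourhood of every direction, $\mu_p^{\rm ch}(x)\ge A\|x\|$ for all $x$. \qed

\appendix

\section{Two classical lemmas}

The first one is the discrete Hardy--Littlewood maximal inequality.

\begin{lemma}\label{l:maximal}
Let $(a_i)$ be a finite sequence of non-negative numbers and let $\lambda>0$.
The number of indices belonging to some interval $I$ with $\sum_{i\in I}a_i>\lambda|I|$ is at most $2\lambda^{-1}\sum_ia_i$.
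\end{lemma}

\begin{proof}
Take a minimal family of such intervals covering all these indices. No index belongs to three of them, so the sum of their lengths is at most $2\lambda^{-1}\sum_ia_i$.
\end{proof}

The second one is the contour argument for oriented percolation; see \cite[Section 10]{Durrett}.

\begin{lemma}\label{l:contour}
There is $\delta_0>0$ with the following property. Suppose that the sites of $\N^2$ are randomly open or closed, and that any $q$ given sites are all closed with probability at most $\delta_0^q$.
Then, with positive probability, there is an infinite up-right path of open sites starting from $(0,0)$.
\end{lemma}

\begin{proof}
Let $\mathbf C$ be the set of ends of the up-right paths from $(0,0)$ whose sites, except possibly the last one, are open. If $\mathbf C$ is infinite, the required path exists.
Otherwise, the outer boundary of the union of the unit squares centered on $\mathbf C$ is a closed contour through $(-\frac12,-\frac12)$, of some length $2q\ge4$.
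Exactly $q$ of its segments are upper or right sides of squares of $\mathbf C$, and the centers of these squares are closed. So the contour determines at least $q/2$ closed sites.
Hence $\mathbf C$ is finite with probability at most $\sum_{q\ge2}4^{2q}\delta_0^{q/2}$, which is less than $1$ for small $\delta_0$.
\end{proof}

\end{document}
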